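# Key polynomials and cdh descent without resolution of singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Zariski and cdh cohomology of $\Omega^j$ agree on every regular scheme of characteristic $p$, answering a question of Huber, Kebekus and Kelly. This follows from a general descent theorem for smooth schemes over arbitrary valuation rings. We also prove purity and homotopy invariance for $p$-torsion tame cohomology over a field, previously known under resolution of singularities. Resolution is replaced by a tower of regular blow-ups built from MacLane–Vaquié key polynomials.

## 1. Introduction

### Previous results

Let $X$ be a smooth variety over a perfect field, and consider
$$H^i_{\rm Zar}(X,\Omega^j)\longrightarrow H^i_{\rm cdh}(X,\Omega^j).\tag{1}$$

- In characteristic $0$, (1) is bijective. This follows from a descent criterion that rests on Hironaka's theorem [Ha04, CHSW08, CHW08].
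- In characteristic $p$, Geisser [Ge06] proved bijectivity assuming resolution of singularities.
- Huber, Kebekus and Kelly proved the case $i=0$ unconditionally and left the general case open [HKK17, Introduction]; see also [HK18].
- Elmanto and Morrow [EM23] proved the analogue for the logarithmic sheaves $\Omega^j_{\log}$.

A related problem concerns modifications $\pi:Y\to X$ of a regular scheme. Chatzistamatiou and Rülling [CR15] proved $R\pi_*\mathcal O_Y=\mathcal O_X$ for projective $\pi$ between excellent regular schemes. Assuming resolution, Hübner [Hü21] deduced purity and homotopy invariance of tame cohomology with $\mathbb Z/p$-coefficients. The recent work [MRS26a, MRS26b] still needs resolution, or dimension at most $3$, for its comparisons on open varieties in characteristic $p$.

### New results

All schemes are quasi-compact and quasi-separated. In characteristic $p$, differentials are taken over $\mathbb F_p$, or equivalently over any perfect ground field.

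**Theorem A.** *Let $X$ be a regular Noetherian $\mathbb F_p$-scheme, or a smooth scheme over a valuation ring of characteristic $p$. Then (1) is bijective for all $i,j$. Moreover, for every $\mathbb F_p$-scheme $S$,*
$$R\Gamma_{\rm cdh}(\mathbb P^n_S,\Omega^j)\simeq\bigoplus_{i=0}^nR\Gamma_{\rm cdh}(S,\Omega^{j-i})[-i].$$

A *theory over $S$* is a presheaf of spectra $F$ on $S$-schemes. Consider the following conditions.

- **(Fin)** $F$ takes cofiltered limits with affine transition maps to colimits.
- **(Zar), (Nis)** $F$ is a Zariski, respectively Nisnevich, sheaf.
- **(Bl)** $F$ takes the blow-up square of $Z\subset X$ to a cartesian square whenever $Z$ is locally cut out by a regular sequence of length two.
- **(Val)** If an $S$-scheme $X$ is smooth over a valuation ring $W$ of finite rank, and $\mathfrak p\subset W$ is prime, then $F(X)\simeq F(X_{W_\mathfrak p})\times_{F(X_{k(\mathfrak p)})}F(X_{W/\mathfrak p})$.

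**Theorem B.** *Let $\Lambda$ be $\mathbb Z$ or a field, and let $F$ be a theory over $\Lambda$ satisfying* (Fin), (Nis), (Bl), (Val). *Then $F(X)\simeq L_{\rm cdh}F(X)$ for every $X$ that is smooth over a $\Lambda$-algebra which is a valuation ring or a Dedekind domain.*

*This applies to $R\Gamma(-,\wedge^j\mathbb L_{-/\Lambda})$, and to every localizing invariant that commutes with filtered colimits, such as $HH$ and $THH$.*

**Theorem C.** (i) *Let $X$ be integral and smooth over a valuation ring, with Riemann–Zariski space $\rho:\mathrm{RZ}(X)\to X$. Then $R\rho_*\mathcal O=\mathcal O_X$.*

(ii) *Let $U$ be regular, separated and of finite type over a field $k$ of characteristic $p$. The tame cohomology $H^i(\mathrm{Spa}(U,k)_t,\mathbb Z/p^n)$ is unchanged when $U$ is replaced by a dense open subscheme or by $U\times\mathbb A^1$. If $U$ is dense and open in a regular proper $k$-scheme $X$, it equals $H^i_{\text{ét}}(X,\mathbb Z/p^n)$.*

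We do not treat general ramified regular schemes of mixed characteristic, and we prove no finiteness theorem for singular varieties. The preprint arXiv:2608.20066, on resolution in positive characteristic, is neither used nor assessed here. The mixed characteristic cases of Theorems B and C lie outside the scope of resolution over fields.

### Method

Maex [Ma26] builds a valuation ring of $K(T)$ from $K^\circ[T]$ along a chain of key polynomials [ML36, Va07]. Each step enlarges a "scalable" ring by a union of complete intersections, and he follows the cotangent complex through these steps.

We make this construction for all valuations at once, realize the steps as limits of regular blow-ups, and follow an arbitrary theory through them. The centres are not reduced, so a single blow-up does not preserve the failure of cdh descent. The main point is Proposition 4.2: if each step is cut into small steps of increasing length, the change is detected on the special fibre. There the limiting local rings are valuation rings.

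The reduction to curves over valuation rings of rank one follows [EM23, BEM25]. The filtration by degree in §3 is modelled on Milnor's computation of $K^M_*(K(T))$. For the sheaf $\mathcal O$ in rank one, the curve case is close to the vanishing theorem of Bartenwerfer and van der Put [vdP82].

## 2. Preliminaries

Let $X$ be integral with function field $L$, and let $S\subset L^\times$ be finite. Write $G_S(X)$ for the closure of the graph of $X\dashrightarrow(\mathbb P^1)^S$. An integral $X$-scheme with function field $L$ maps to $G_S(X)$, uniquely, exactly when each $s\in S$ or its inverse is locally regular on it. For a ring $R$, the scheme $G_S(R)$ is covered by the spectra of the rings $R[s^{\epsilon(s)}:s\in S]$ with $\epsilon(s)=\pm1$. So $G_S$ takes filtered unions of rings to limits with affine transition maps.

The *local rings* of a cofiltered system of schemes $(Y_i)$ are the rings $\operatorname{colim}\mathcal O_{Y_i,y_i}$ for $(y_i)\in\lim|Y_i|$.

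**Lemma 2.1.** *Let $P_i$ be Zariski sheaves of spectra on the $Y_i$, with compatible pullback maps. Assume that the $\dim Y_i$ are bounded, or that the homotopy groups of all $P_i(U)$ vanish above a fixed degree. If $\operatorname{colim}(P_i)_{y_i}=0$ for all $(y_i)$, then $\operatorname{colim}P_i(Y_i)=0$.*

*Proof.* The space $\lim|Y_i|$ is spectral, and its quasi-compact opens and their finite covers come from some $Y_i$. So $U\mapsto\operatorname{colim}P_i(U_i)$ is a sheaf with zero stalks. It is hypercomplete, and hence zero. In the first case this is because the space has finite Krull dimension [CM21, §3]; in the second, because the sheaf is truncated. ∎

We use four known facts.

**(K1)** The local rings of an étale algebra over a valuation ring, and their henselizations, are valuation rings [St, 0ASF]. Localizations and prime quotients of henselian valuation rings are henselian.

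**(K2)** On a scheme of finite Krull dimension, a Nisnevich sheaf of spectra with zero stalks is zero [CM21, §3].

**(K3)** Over a base of finite valuative dimension, let $F$ satisfy (Fin). Then $L_{\rm cdh}F$ satisfies (Fin), (Nis) and (Bl), is nil-invariant, and agrees with $F$ on henselian valuation rings. A cdh sheaf satisfying (Fin) is zero if it vanishes on henselian valuation rings of finite rank. See [GK15], [EHIK21, §2] and [BEM25, §2].

**(K4)** For a valuation ring $W\supset\mathbb F_p$, the complex $\mathbb L_{W/\mathbb F_p}$ is a flat module in degree $0$ [GR03, 6.5.8, 6.5.21].

## 3. The tower of key polynomials

Let $V$ be a valuation ring with fraction field $K$, and put $L=K(T)$. Well-order the monic irreducible polynomials as $(\phi_\beta)_{\beta<\lambda}$, with non-decreasing degrees and $\phi_0=T$. For $\beta\le\lambda$, let $N_\beta\subset L^\times$ be generated by $K^\times$ and the $\phi_\alpha$ with $\alpha<\beta$. Put $A_\beta=K[T][N_\beta]$.

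Fix a valuation $w$ of $L$, of any rank, whose ring $O_w$ contains $V[T]$. Let $B_\beta$ be the ring generated by $T$ and $N_\beta\cap O_w$. Let $R_\beta=R_\beta(w)$ be its localization at the prime $\{w>0\}$.

As $w$ varies, the $R_\beta(w)$ are exactly the local rings of the system $(G_S(\mathbb A^1_V))_{S\subset N_\beta}$. We have $R_\lambda=O_w$, and $R_\beta=\bigcup_{\alpha<\beta}R_\alpha$ for limit ordinals $\beta$.

Fix $\beta<\lambda$ and write $\phi=\phi_\beta$, $n=\deg\phi$, $N=N_\beta$. Every nonzero polynomial of degree $<n$ lies in $N$. For $g\in K[T]_{(\phi)}$, let $r(g)$ be the polynomial of degree $<n$ congruent to $g$ modulo $\phi$. If $\beta>0$, let $J$ be the set of nonzero elements among
$$\frac{ab}{r(ab)}-1\quad(a,b\ne0\text{ of degree}<n),\qquad\frac{\phi_\alpha}{r(\phi_\alpha)}-1\quad(\alpha<\beta,\ \deg\phi_\alpha=n).$$
If $\beta=0$, put $J=\{T\}$. We have $ab-r(ab)=q\phi$ with $\deg q<n$, and $\phi_\alpha-r(\phi_\alpha)=\phi$. Hence $J\subset\phi N$.

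Call $\beta$ *key* (for $w$) if $w(j)>0$ for all $j\in J$.

**Lemma 3.1.** (a) *If $\beta$ is not key, then $\phi\in N\cdot R_\beta^\times$ and $R_{\beta+1}=R_\beta$.*

(b) *Suppose $\beta$ is key. Then $w(g)=w(r(g))$ for $g\in N$, and $w\circ r$ is a valuation $\bar w$ of the field $K[T]/(\phi)$. Moreover $J\subset R_\beta$, and reduction modulo $\phi$ induces $R_\beta/(J)\cong O_{\bar w}$.*

*Proof.* The case $\beta=0$ is clear. Let $\beta>0$, so that $1+J\subset N$.

(a) Take $j\in J$ with $w(j)\le0$ and put $s=1+j$. If $w(s)\ge0$, then $j=s-1$ is a unit of $R_\beta$. Otherwise $j/s=1-s^{-1}$ is a unit. So $\phi\in NR_\beta^\times$, and hence $N_{\beta+1}\cap O_w\subset R_\beta$.

(b) Since $w(1+j)=0$, we have $J\subset R_\beta$. Let $U\subset N$ be the group generated by $1+J$. The map $N\to N/U$, $g\mapsto r(g)$, is a homomorphism, and it agrees with the projection on generators. Thus $g/r(g)\in U\subset1+(J)$ for all $g\in N$. This gives the first two claims.

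Taking representatives of degree $<n$ now defines a ring map $\iota:O_{\bar w}\to R_\beta/(J)$. The ring $B_\beta$ is additively spanned by $N\cap O_w$, so reduction maps it into $O_{\bar w}$, and $b\equiv r(b)\bmod(J)$ for $b\in B_\beta$. In particular $w(b)=0$ implies $w(r(b))=0$. So reduction extends to $R_\beta$, kills $J$, and induces an inverse to $\iota$. ∎

The next lemma is MacLane's augmentation together with Maex's description of its unit ball. We reprove it because we need arbitrary rank.

**Lemma 3.2.** *Let $\beta$ be key. Let $\gamma\in w(L^\times)\otimes\mathbb Q$ satisfy $w(j/\phi)+\gamma>0$ for all $j\in J$. Then*
$$u\Big(\sum a_i\phi^i\Big)=\min_i\,(w(a_i)+i\gamma)\qquad(\deg a_i<n)$$
*defines a valuation of $L$ that agrees with $w$ on $N$. The ring $A_{\beta+1}\cap O_u$ is additively spanned by $N_{\beta+1}\cap O_u$.*

*Proof.* For nonzero $a,b$ of degree $<n$, write $ab=r(ab)+q\phi$. Then $w(r(ab))=w(ab)<w(q)+\gamma$. Hence $u(gh)\ge u(g)+u(h)$ for $g=\sum a_i\phi^i$ and $h=\sum b_l\phi^l$.

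Let $i,l$ be the least indices at which the two minima are attained. In the coefficient of $\phi^{i+l}$ in $gh$, the term $r(a_ib_l)$ has strictly smaller value than every other contribution. So equality holds, and $u$ is a valuation.

It agrees with $w$ on polynomials of degree $<n$. It also agrees with $w$ on the remaining generators $\phi_\alpha=r(\phi_\alpha)+\phi$ of $N$, because $\gamma>w(r(\phi_\alpha))=w(\phi_\alpha)$.

Finally, an element of $A_{\beta+1}$ has the form $g/\theta$ with $g\in K[T]$ and $\theta\in N_{\beta+1}$. It is the sum of the terms $a_i\phi^i/\theta$, each of value at least $u(g/\theta)$. ∎

Borrowing Maex's term, call $\alpha$ *scalable* if $\alpha=0$ or if $\alpha$ is the successor of a key index. For scalable $\alpha$ there is a valuation $u$ of $L$ with
$$u=w\text{ on }N_\alpha,\qquad u(L^\times)=u(N_\alpha),\qquad u\le w\text{ on }A_\alpha,\qquad B_\alpha=A_\alpha\cap O_u.\tag{2}$$
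For $\alpha=0$ take the Gauss extension of $w|_K$. For $\alpha=\beta+1$ take $\gamma=w(\phi_\beta)$ in Lemma 3.2.

By (2), $R_\alpha$ is normal and contained in $O_u$. By Lemma 3.1(a) and transfinite induction, every $\beta\le\lambda$ satisfies
$$R_\beta=\bigcup_\alpha R_\alpha,\qquad N_\beta\subset\bigcup_\alpha N_\alpha R_\alpha^\times\qquad(\alpha\le\beta\text{ scalable}).\tag{3}$$
In particular every $R_\beta$ is normal.

**Lemma 3.3.** *Let $\alpha$ be scalable and $0\ne\phi\in K[T]$. Choose $f\in\phi N_\alpha$ with $u(f)=0$. Then $f\in R_\alpha$, and every $\theta\in N_\alpha\cap R_\alpha$ is a nonzerodivisor on $R_\alpha/f$.*

*Proof.* By (2), $f\in B_\alpha$. If $\theta h=fg$ with $g,h\in B_\alpha$, then $u(g/\theta)=u(h)\ge0$, so $h\in fB_\alpha$. Now localize. ∎

**Lemma 3.4.** *Suppose that $V$ is non-discrete of rank one, with maximal ideal $\mathfrak m$ and residue field $k$, and that $O_w\cap K=V$. Then $R_\beta/\mathfrak mR_\beta$ is a filtered colimit of valuation rings of finite rank.*

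*Proof.* By (3) it suffices to treat $R=R_\alpha$ with $\alpha$ scalable. The value group of $V$ is dense, so $\mathfrak mO_u$ is radical, hence prime. By (2), $\mathfrak mB_\alpha=A_\alpha\cap\mathfrak mO_u$. So $R/\mathfrak mR$ is a domain of transcendence degree at most $1$ over $k$, and has dimension at most $1$.

If no index $\ge\alpha$ is key, then $R=O_w$ and we are done. Otherwise let $\beta\ge\alpha$ be the first key index. By (3), $R_\beta=R$ and $N_\beta\subset N_\alpha R^\times$. Choose $f\in\phi_\beta N_\alpha$ as in Lemma 3.3. Then $f\in(J)$ by Lemma 3.1(b).

Conversely, each $j\in J$ equals $f\theta\eta$ with $\theta\in N_\alpha$ and $\eta\in R^\times$. Here $u(\theta)=u(j)\ge0$, so $\theta\in R$. Thus $(J)=fR$, and $R/(\mathfrak m,f)=O_{\bar w}/\mathfrak mO_{\bar w}$. This is a field, because $\bar w$ has rank one and $\mathfrak m$ has elements of arbitrarily small value.

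So $R/\mathfrak mR$ is a local domain of dimension at most $1$ with principal maximal ideal. All its primes are finitely generated, so it is Noetherian. It is therefore a field or a discrete valuation ring. ∎

## 4. Small blow-ups

**Lemma 4.1.** *Let $\Gamma\subset\mathbb R$ be a dense subgroup, and let $\mathcal T\subset\mathbb Q\Gamma$ be a finite set of positive numbers. Write $d(t)$ for the order of $t$ in $\mathbb R/\Gamma$. Let $\delta>0$, and let $\sigma\in\Gamma$ be positive and larger than all $t\in\mathcal T$. Then there are $0=\sigma_0<\dots<\sigma_m=\sigma$ in $\Gamma$ such that:*

- *the gaps $\varepsilon_a=\sigma_a-\sigma_{a-1}$ satisfy $\varepsilon_1\le\dots\le\varepsilon_m\le\delta$;*
- *each $t\in\mathcal T$ equals $\sigma_{a-1}+\varepsilon_a/d(t)$ for some $a$.*

*Proof.* By density, for any integer $h\ge1$, an interval of length $\ell\in\Gamma$ can be cut into $h$ pieces with non-decreasing lengths in $\Gamma\cap[\ell/2h,2\ell/h]$. This settles the case $\mathcal T=\emptyset$.

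Otherwise put $t=\max\mathcal T$ and $\ell_0=\sigma-t$, and choose $h$ with $2\ell_0/h\le\delta$. Choose $\sigma'\in\Gamma$ with $0<\sigma'<t$, larger than the other elements of $\mathcal T$, and so close to $t$ that
$$\varepsilon:=d(t)(t-\sigma')\le\ell_0/4h.$$
Then $\varepsilon\in\Gamma$. The interval $[\sigma'+\varepsilon,\sigma]$ has length in $[\ell_0/2,\ell_0]$, so it can be cut into $h$ pieces with non-decreasing lengths in $[\varepsilon,\delta]$. Precede these by $[\sigma',\sigma'+\varepsilon]$, and apply induction to $(\mathcal T\setminus\{t\},\varepsilon,\sigma')$. ∎

For a theory $C$ and a morphism $Y\to X$, put $Q(Y,X)=\operatorname{cofib}(C(X)\to C(Y))$.

**Proposition 4.2.** *Let $R$ be a domain with fraction field $L$, and put $X=\operatorname{Spec}R$. Let $N\subset L^\times$ be a subgroup, and let $w:N\to\mathbb R$ be a homomorphism with dense image such that $N\cap R=\{w\ge0\}$. Let $0\ne f\in R$, and assume that all elements of $N\cap R$ are nonzerodivisors on $R/f$.*

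*Let $S\subset Nf^{\mathbb Z}$ be finite, and let $\varpi\in N$ have $w(\varpi)>0$. Then there are a finite set $S'\subset Nf^{\mathbb Z}$ and $X$-morphisms $G_{S'}(R)\to Y\to G_S(R)$ such that*
$$\pi_*Q(Y,X)\longrightarrow\pi_*Q(Y/\varpi,X/\varpi)$$
*is injective for every theory $C$ over $X$ satisfying* (Bl).

*Proof.* If $f$ is a unit, take $Y=X$. Otherwise, after inverting elements of $S$ and discarding those in $R$, we may assume that each $s\in S$ has the form $\theta f^e$ with $\theta\in N$, $e>0$ and $t(s):=-w(\theta)/e>0$.

Apply Lemma 4.1 to $\Gamma=w(N)$, the numbers $t(s)$, and $\delta=w(\varpi)$. Choose $\varpi_a\in N$ of value $\varepsilon_a$, and put $f_a=f/(\varpi_1\cdots\varpi_a)$. Thus $\varpi_1\mid\varpi_2\mid\dots\mid\varpi_m\mid\varpi$ in $R$.

*Step 1: the blow-ups.* A *marked chart* $(x,y)$ on a modification of $X$ is an affine open $\operatorname{Spec}B$ with a regular sequence $x,y\in B\cap Nf^{\mathbb Z}$ such that $B/(x,y)=R/(f,\varpi_a)$ for some $a$. Its *centre* $V(x,y)$ is closed in the modification, since it embeds as a closed subscheme of $X$. As $B$ is a domain, $y,x$ is also a regular sequence.

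Blowing up the centre replaces the chart by the spectra of $B[z]/(xz-y)$ and $B[z]/(yz-x)$. These are marked charts $(x,y/x)$ and $(x/y,y)$, with centres isomorphic to the old one. If the centre of each marked chart of a cover meets no other chart, the same holds after the blow-up.

Start with $X$, marked by $(f_0,\varpi_1)$, and call this the *leading* chart. For $a=1,\dots,m$, do the following.

1. Blow up the centre of the leading chart $(f_{a-1},\varpi_a)$. This gives a chart $U_a=(f_{a-1},f_a^{-1})$ and a new leading chart $(f_a,\varpi_a)$.
2. Blow up centres of charts arising from $U_a$ until, on each of these charts, every $s\in S$ or its inverse is regular.
3. If $a<m$, change the marking of the leading chart to $(f_a,\varpi_{a+1})$.

Operation 3 is allowed because the ring of the leading chart modulo $f_a$ is $R/f$. It does not change the support of the centre.

Operation 2 can be completed in finitely many steps. On $U_a=(x,y)$ we have $xy=\varpi_a$, and $s=\theta'x^e$ with $w(\theta')=e(\sigma_{a-1}-t(s))$. If $t(s)\le\sigma_{a-1}$, then $s$ is regular. If $t(s)\ge\sigma_a$, then $s^{-1}$ is regular. Otherwise $t(s)=\sigma_{a-1}+\varepsilon_a/d$ with $d\mid e$, so
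$$s=\text{unit}\cdot x^{e-e/d}y^{-e/d}.$$
Consider a monomial $x^by^{-c}$ with $b,c>0$. After one blow-up, it or its inverse is regular on one chart, and the sum of the absolute values of its exponents has dropped on the other. So the process terminates for each $s$ in turn.

On the last leading chart every $s$ is regular, since $\sigma_m>t(s)$.

We obtain blow-ups $Y=Y_l\to\dots\to Y_0=X$, with centres $Z_i\subset Y_{i-1}$ and exceptional divisors $E_i\subset Y_i$. The element $\varpi$ vanishes on every $Z_i$, and $Y$ maps to $G_S(R)$. If $S'$ contains $x/y$ for every centre $(x,y)$ used, then $G_{S'}(R)$ maps to $Y$.

*Step 2: each inclusion $E_i\to Y_i$ lifts to $Y$.* We maintain a lift of $E_i$ with the following property for every marked chart $(x,y)$:

> Either $E_i$ misses the centre, or on the preimage of the chart in $E_i$ one of $x,y$ is zero and the other is a nonzerodivisor. For the leading chart, the one that is zero is $y$.

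A newly created exceptional divisor has this property. On $(x,y/x)$ it is given by $x=0$, with coordinate $y/x$. On $(x/y,y)$ it is given by $y=0$, with coordinate $x/y$. It misses all other charts.

The property implies that the ideal of the next centre becomes invertible on $E_i$, so $E_i$ lifts to the next blow-up. If $E_i$ missed the centre, it misses both new centres. If $y=0$ and $x$ is a nonzerodivisor, the lift lands in the chart $(x,y/x)$, satisfies $y/x=0$, and misses the other new chart. The case $x=0$ is symmetric.

Operation 3 preserves the property because $\varpi_a\mid\varpi_{a+1}$. This is where the gaps must be non-decreasing.

*Step 3: detection.* The lifts give maps $Q(Y,X)\to Q(E_i,Z_i)$, and these factor through $Q(Y/\varpi,X/\varpi)$. It suffices to show that they are jointly injective on homotopy groups. We use induction on $l$ and the cofibre sequence
$$Q(Y_{l-1},X)\to Q(Y_l,X)\to Q(Y_l,Y_{l-1})\simeq Q(E_l,Z_l),$$
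where the equivalence is (Bl). A class killed by all the maps comes from a class on $Q(Y_{l-1},X)$. That class is killed by the maps for $i<l$, so it is zero. ∎

## 5. The vanishing theorem

**Proposition 5.1.** *Let $V$ be a valuation ring of rank at most $1$. Let $C$ be a theory over $\mathbb A^1_V$ that satisfies* (Fin), (Zar), (Bl) *and vanishes on valuation rings of finite rank. Then $C(\mathbb A^1_V)=0$.*

*Proof.* By Lemma 2.1, $C$ vanishes on regular curves over fields. This settles rank $0$.

In rank $1$, every ring between $V[T]$ and $L=K(T)$ has dimension at most $2$, so Lemma 2.1 applies to all the systems below. Put
$$C_\beta=\operatorname*{colim}_{S\subset N_\beta}C(G_S(\mathbb A^1_V)).$$
Then $C_0=C(\mathbb A^1_V)$, and $C_\lambda=0$ by Lemma 2.1.

Suppose $V$ is discrete. Each $G_S(\mathbb A^1_V)$ is dominated by a sequence of blow-ups of regular surfaces in closed points [St, 0AHI]. These blow-ups preserve $C$, by (Bl) and the vanishing on points and projective lines over fields. So $\pi_*C_0\to\pi_*C_\lambda$ is injective, and $C_0=0$.

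Now suppose $V$ is not discrete. At limit ordinals $C_\beta$ is the colimit of the earlier terms. So it suffices to show that each $C_\beta\to C_{\beta+1}$ is an equivalence. Apply Lemma 2.1 to the sheaves $U\mapsto\operatorname{colim}_{S\subset N_{\beta+1}}Q(G_S(U),U)$ on the schemes that define $C_\beta$. By (Fin), it is enough to prove, for each $R=R_\beta(w)$, that
$$Q_\infty:=\operatorname*{colim}_{S\subset N_{\beta+1}}Q(G_S(R),R)=0.$$

If $K\subset O_w$, or if $\beta$ is not key, then $R_{\beta+1}=R$ and $G_S(R)=\operatorname{Spec}R$. So assume that $O_w\cap K=V$ and that $\beta$ is key. Then $w$ is real-valued on $N_\beta$, by Lemma 3.1(b).

The local rings of the system $(G_S(R))_S$ have the form $R_{\beta+1}(w')$. Lemmas 3.4 and 2.1 therefore give
$$C(R/\mathfrak mR)=0,\qquad\operatorname*{colim}_SC(G_S(R)\otimes_Vk)=0.$$
Let $\alpha$ run over the scalable indices $\le\beta$, and let $\varpi$ run over the nonzero elements of $\mathfrak m$. By (3) and (Fin),
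$$Q_\infty=\operatorname*{colim}_{\alpha,S}Q(G_S(R_\alpha),R_\alpha),\qquad\operatorname*{colim}_{\alpha,S,\varpi}Q(G_S(R_\alpha)/\varpi,R_\alpha/\varpi)=0.$$

So any $c\in\pi_*Q_\infty$ is represented, at some $(\alpha,S)$, by a class whose restriction modulo some $\varpi$ is zero. By (3), after increasing $\alpha$ and multiplying the elements of $S$ by units of $R_\alpha$, we may assume $S\subset N_\alpha\phi_\beta^{\mathbb Z}$.

By Lemma 3.3, Proposition 4.2 applies to $R_\alpha$, $N_\alpha$ and a suitable $f\in\phi_\beta N_\alpha$. Our class vanishes in $Q(Y,R_\alpha)$, hence in $Q(G_{S'}(R_\alpha),R_\alpha)$, where we may assume $S\subset S'$. Since $S'\subset N_{\beta+1}$, we get $c=0$. ∎

**Theorem 5.2.** *Let $X$ be smooth over a valuation ring $V$ of finite rank. Let $C$ be a theory over $X$ that satisfies* (Fin), (Zar), (Bl), (Val) *and vanishes on valuation rings of finite rank. Then $C(X)=0$.*

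*Proof.* For a smooth morphism $g:X\to Y$, the theory $g_*C=C(X\times_Y-)$ again satisfies the four conditions. We use induction on the relative dimension $n$, for all $V$, $X$ and $C$ at once. The case $n=0$ follows from (K1) and Lemma 2.1.

By (Zar) we may assume that there is an étale map $g:X\to\mathbb A^n_V$. By the case $n=0$, the theory $g_*C$ vanishes on valuation rings of finite rank. So we may assume $X=\mathbb A^n_V$.

Let $n=1$. If $V$ has rank at most $1$, use Proposition 5.1. Otherwise choose a prime $\mathfrak p$ that is neither zero nor maximal. The rings $V_\mathfrak p$, $V/\mathfrak p$ and $k(\mathfrak p)$ have smaller rank, so (Val) and induction on the rank apply.

Let $n>1$, and let $g:\mathbb A^n_V\to\mathbb A^{n-1}_V$ be a projection. By the case $n=1$, the theory $g_*C$ vanishes on valuation rings of finite rank. By the case $n-1$, we get $C(X)=g_*C(\mathbb A^{n-1}_V)=0$. ∎

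## 6. Proofs of Theorems A and B

### The general statement of Theorem B

Put $F'=L_{\rm cdh}F$. We first show that $F'$ satisfies (Val), following [EHIK21, §3].

Given $X$, $W$ and $\mathfrak p$ as in (Val), form the square in (Val) for every $X$-scheme. Its total fibre is a cdh sheaf satisfying (Fin). By (K3), it suffices to treat a henselian valuation ring $W'$ of finite rank over $X$.

The image of $\operatorname{Spec}W'$ in $\operatorname{Spec}W$ is an interval. If it misses $\mathfrak p$, the square is trivially cartesian. Otherwise let $\mathfrak q_1\subset\mathfrak q_2$ be the smallest and largest primes over $\mathfrak p$. Up to nilpotents, the square consists of $W'$, $W'_{\mathfrak q_2}$, $W'/\mathfrak q_1$ and $(W'/\mathfrak q_1)_{\mathfrak q_2}$. On these rings $F'=F$, by (K1) and (K3). The square is cartesian by (Val) for $(W',\mathfrak q_2)$ and $(W'/\mathfrak q_1,\mathfrak q_2/\mathfrak q_1)$, and two-out-of-three.

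Hence $C=\operatorname{fib}(F\to F')$ satisfies (Fin), (Nis), (Bl) and (Val). It vanishes on henselian valuation rings by (K3), and so on all valuation rings of finite rank by (K1) and (K2).

By Theorem 5.2, $C$ vanishes on smooth schemes over valuation rings of finite rank. Every valuation ring over $\Lambda$ is a filtered union of such rings, so (Fin) removes the bound on the rank. For a Dedekind base, apply Lemma 2.1 on the base. ∎

### The examples in Theorem B

In (Val), write $W_\mathfrak p=W[1/\pi]$. Then $\mathfrak p\subset\pi W$. So for a flat $W$-algebra $B$, the map $B\to B'=B/\mathfrak pB$ is an isomorphism modulo $\pi$, and $\pi$ is a nonzerodivisor on both rings.

*Localizing invariants.* Perfect complexes supported on $\pi=0$ are the same over $B$ and over $B'$ [TT90, 2.6.3]. With localization this gives (Val), and the same two results give (Nis). Condition (Fin) is [TT90, 3.20]. Condition (Bl) follows from Thomason's decomposition of perfect complexes on a regular blow-up [Th93, Kh20].

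*Hodge cohomology.* Put $F^j=R\Gamma(-,\wedge^j\mathbb L_{-/\Lambda})$. Conditions (Fin) and (Nis) are standard. By base change, $\mathbb L_{B'/B}\otimes^L_BB/\pi=0$. So $\pi$ acts invertibly on the fibre of $F^j(B)\to F^j(B')$, which gives (Val).

Condition (Bl) is local on the base of the blow-up. Locally, the square is a Tor-independent base change of the square for the blow-up $b:\widetilde{\mathbb A}\to\mathbb A^2_\Lambda$ of the origin. The functor $B\mapsto\bigoplus_j\wedge^j\mathbb L_{B/\Lambda}[j]$ takes derived pushouts to relative tensor products of graded algebras. So it suffices to treat $b$.

Let $E\cong\mathbb P^1_\Lambda$ be its exceptional divisor. The claim follows from $Rb_*\mathcal O=\mathcal O$ and the exact sequences
$$0\to b^*\Omega^1_{\mathbb A^2}\to\Omega^1_{\widetilde{\mathbb A}}\to\Omega^1_E\to0,\qquad0\to b^*\Omega^2_{\mathbb A^2}\to\Omega^2_{\widetilde{\mathbb A}}\to\mathcal O_E(-1)\to0.\qquad∎$$

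### Proof of Theorem A

Take $\Lambda=\mathbb F_p$. By (K4), the map $F^j\to R\Gamma_{\rm Zar}(-,\Omega^j)$ is an equivalence on smooth schemes over valuation rings. By (K3), it follows that $L_{\rm cdh}F^j=R\Gamma_{\rm cdh}(-,\Omega^j)$. Theorem B now shows that (1) is bijective for smooth schemes over valuation rings.

A regular Noetherian $\mathbb F_p$-algebra is a filtered colimit of smooth ones, by Popescu's theorem [St, 07GC]. So the regular case follows from (Fin) and (Zar).

The map in the projective bundle formula is given by powers of $c_1(\mathcal O(1))$. Both sides are cdh sheaves in $S$ satisfying (Fin). By (K3) we may take $S$ to be the spectrum of a valuation ring. By the first part, the claim is then the classical formula for Zariski cohomology. ∎

## 7. Proof of Theorem C

For an integral scheme $X$, put
$$H(X)=R\Gamma(\mathrm{RZ}(X),\mathcal O)=\operatorname*{colim}_SR\Gamma(G_S(X),\mathcal O).$$
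Call a domain $A$ *acyclic* if $A\simeq H(A)$. We use three properties.

**(H1)** Valuation rings are acyclic. So are localizations and filtered unions of acyclic domains. This is clear from the formula.

**(H2)** If $(Y_i)$ is a cofiltered system of modifications of $X$ with acyclic local rings, then $H(X)=\operatorname{colim}R\Gamma(Y_i,\mathcal O)$. This follows from Lemma 2.1, since $H(Y_i)=H(X)$.

**(H3)** If a domain $A'$ is a localization of an étale $A$-algebra, then $H(A')=H(A)\otimes_AA'$. To see this, apply (H2) and (K1) to the system $G_S(A)\otimes_AA'$.

**Proposition 7.1.** *For every valuation ring $V$, the ring $V[T]$ is acyclic.*

*Proof.* Use the tower of §3 and Lemma 2.1, as in Proposition 5.1. It suffices to show, for $R=R_\beta(w)$ with $\beta$ key, that
$$R\simeq\operatorname*{colim}_{S\subset N_{\beta+1}}R\Gamma(G_S(R),\mathcal O).$$
The local rings $R_{\beta+1}(w')$ of this system are normal. So by Lemma 2.1 we may replace $G_S(R)$ by its normalization $Y$. Since $R$ is normal, $H^0(Y,\mathcal O)=R$. We show that the higher cohomology of $Y$ vanishes.

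The scheme $Y$ is unchanged if we replace elements of $S$ by nonzero powers or discard elements of $R$. So we may assume that $S=\{s_1,\dots,s_m\}$, where
$$s_i=\theta_i\phi_\beta^e\notin R,\qquad\theta_i\in N_\beta,\qquad e>0,\qquad s_i/s_{i+1}\in R.$$
Put $D_0=Y$, and let $D_i\subset Y$ be the open set where $s_i$ is regular. Let $U_i\subset D_{i-1}$ be the open set where $s_i^{-1}$ is regular. Then $D_{i-1}=U_i\cup D_i$. The sets $U_i$ and $D_m$ are preimages of standard charts of $G_S(R)$, so they are affine. Also $U_i\cap D_i$ is the spectrum of the normalization of $R[s_i^{\pm1}]$. By Mayer–Vietoris and descending induction on $i$, it is enough to show
$$\mathcal O(U_i\cap D_i)=\mathcal O(U_i)+\mathcal O(D_i).\tag{4}$$

Put $s=s_i$ and $\gamma=-w(\theta_i)/e$. For $j\in J$, the element $j^e/s\in N_\beta$ has positive value, since otherwise $s\in j^eR\subset R$. So Lemma 3.2 applies to $\gamma$ and gives a valuation $u$ with $u(s)=0$.

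Let $M=N_{\beta+1}\cap O_u$. The $R$-span of $M$ is a localization of $A_{\beta+1}\cap O_u$, so it is normal. It contains $s^{\pm1}$, and hence contains $\mathcal O(U_i\cap D_i)$. If $g\in M$ has $\phi_\beta$-exponent $d$, then $g^e/s^d\in N_\beta\cap O_u\subset R$. So $g$ is regular on $D_i$ if $d\ge0$, and on $U_i$ if $d\le0$. This proves (4). ∎

*Proof of Theorem C(i).* The local rings of the system $G_S(\mathbb A^{n-1}_V)\times\mathbb A^1$ are localizations of rings $W[T]$ with $W$ a valuation ring. By Proposition 7.1 and (H2), $H(\mathbb A^n_V)=H(\mathbb A^{n-1}_V)[T]$. So polynomial rings over $V$ are acyclic. Now apply (H3). ∎

For a local domain $(O,\mathfrak n,\kappa)$ and a valuation ring $W$ of $\kappa$, write $O^+\subset O$ for the preimage of $W$.

**Lemma 7.2.** *If $O$ is a local ring of a regular scheme of finite type over a field of characteristic $p$, then $O^+$ is acyclic.*

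*Proof.* First let $O\to O'$ be any essentially étale local map of local domains with the same residue field. We claim that $O^+\to O'^+$ is essentially étale.

Write $O'=(O[y]/(g))_{(\mathfrak n,y)}$, with $g(0)\in\mathfrak n$ and $g'(0)$ a unit. After rescaling $y$ and $g$ by units, we may assume that $g\in O^+[y]$ and $g'(0)=1$. Let $E$ be the localization of $O^+[y]/(g)$ at the ideal generated by $y$ and the maximal ideal of $O^+$. It is essentially étale over $O^+$, and $E/\mathfrak nE=W$.

Put $\Sigma=O^+\setminus\mathfrak n$. Since $\sigma\mathfrak n=\mathfrak n$ for $\sigma\in\Sigma$, the ideal $\mathfrak nE$ is also an ideal of $\Sigma^{-1}E$, with quotient $\kappa$. As $1+\mathfrak nE$ consists of units, $\Sigma^{-1}E$ is local, and so it equals $O'$. Hence $E=O'^+$, which proves the claim. By (H3) and faithful flatness, $O^+$ is acyclic if and only if $O'^+$ is.

Now let $O$ be as in the lemma. By (H1) we may assume that $O$ is essentially of finite type over $\mathbb F_p$. Lift a separating transcendence basis of $\kappa$ to obtain a subfield $k_0\subset O$ with $\kappa/k_0$ finite separable. Let $O'$ be the localization of $O\otimes_{k_0}\kappa$ at the kernel of the map to $\kappa$. It is essentially étale both over $O$ and over $P=\kappa[t_1,\dots,t_d]_{(t)}$, where the $t_i$ are regular parameters.

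So it suffices to treat $P^+$. This ring is a filtered union of localizations of the polynomial rings $W[t_1/c,\dots,t_d/c]$, for $0\ne c\in W$. These are acyclic by part (i). ∎

*Proof of Theorem C(ii).* We use three results of [Hü21] that do not depend on resolution.

- The Artin–Schreier sequence $0\to\mathbb Z/p\to\mathcal O^+\to\mathcal O^+\to0$ is exact on the tame site.
- The tame cohomology of $\mathcal O^+$ equals its cohomology on the topological space $\mathrm{Spa}(U,k)$. These are the last two isomorphisms in the chain displayed in the introduction of [Hü21]; resolution enters there in the first.
- For proper $k$-schemes, tame and étale cohomology agree.

By the third result, only the two invariance statements need proof. By dévissage and the first two results, it suffices to prove them for $R\Gamma(\mathrm{Spa}(U,k),\mathcal O^+)$.

We may assume that $U$ is connected. Let $X$ be any proper integral model of its function field. The points of $\mathrm{Spa}(U,k)$ with generic support form a subspace $\iota:\mathrm{RZ}(X)\to\mathrm{Spa}(U,k)$. At a point $(x,W)$, the stalk of $\mathcal O^+$ is the ring $O^+$ attached to $O=\mathcal O_{U,x}$ and $W$. The preimages under $\iota$ of the affinoid neighbourhoods of this point have limit $\mathrm{RZ}(O^+)$. So the stalk of $R\iota_*\mathcal O$ is $H(O^+)$. Lemma 7.2 therefore gives
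$$R\Gamma(\mathrm{Spa}(U,k),\mathcal O^+)\simeq H(X).$$

The right side depends only on the function field, which proves invariance under dense open immersions. Finally, (H2) and Proposition 7.1 give
$$H(X\times\mathbb P^1)=\operatorname*{colim}_SR\Gamma(G_S(X)\times\mathbb P^1,\mathcal O)=H(X),$$
which proves homotopy invariance. ∎
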